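# Explicit lossless dimension expanders over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$, every sufficiently large constant $d$ and every field $F$, including $\mathbb F_2$, we construct in deterministic polynomial time linear maps $\Gamma_1,\dots,\Gamma_d:F^n\to F^n$ such that $\dim\sum_j\Gamma_jW\ge(1-\varepsilon)\min(d\dim W,n)$ for every subspace $W$. The previous explicit lossless construction needed a finite field with $\Omega(n)$ elements. The proof is elementary. It counts dimensions in a skew quasi-cyclic code, and it uses a new iterated zig-zag construction of increasing maps.

## 1. Introduction

A *dimension expander* of degree $d$ is a list of linear maps $\Gamma_1,\dots,\Gamma_d:F^n\to F^n$ such that $\sum_j\Gamma_jW$ is substantially larger than $W$ for every subspace $W$ that is not too large. Trivially,
$$\dim\sum_j\Gamma_jW\le\min(d\dim W,n).$$
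The expander is *lossless* if it attains this bound up to a factor $1-\varepsilon$. Random maps of constant degree are lossless over every finite field (see [GRX], and [JR] for sharp results on random maps). The problem is to construct them explicitly.

### Previous results

The problem of explicit dimension expanders was posed by Barak, Impagliazzo, Shpilka and Wigderson in 2004 (see [DW1]). Lubotzky and Zelmanov [LZ] obtained constant degree in characteristic zero.

Over arbitrary fields, Dvir and Shpilka [DS] obtained logarithmic degree, and Dvir and Wigderson [DW1] obtained near-constant degree. Bourgain [B] and Bourgain and Yehudayoff [BY] reached constant degree using expansion in $\mathrm{SL}_2(\mathbb R)$.

The best explicit expansion factors for constant degree $d$ over finite fields are as follows.

| Source | Field | Expansion factor |
|---|---|---|
| Bourgain–Yehudayoff [BY], with powering | any | $d^{a}$ for a small $a>0$ |
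| Forbes–Guruswami [FG] | size $\ge\mathrm{poly}(n)$ | $\Omega(\sqrt d)$ |
| Guruswami–Resch–Xing [GRX] | size $\ge n^{a}$ | $\Omega(ad)$ |
| Guruswami–Resch–Xing [GRX] | size $\Omega(n)$ | $(1-\varepsilon)d$ |
| **This paper** | **any** | $(1-\varepsilon)d$ |

The large fields in [FG, GRX] come from subspace designs. These constructions need a bounded number of subspaces that work against test subspaces of linear dimension. The small-field designs of [GXY] and the recent ones of [GRSZ, GGH, CDG] do not reach this regime. To our knowledge, even expansion $\Omega(d)$ was not known explicitly over any fixed finite field.

### The new result

We allow the domain to be $C$ times as large as the target. The usual problem is the case $C=1$.

**Theorem 1.** There is an absolute constant $c_0$ with the following property. Fix a prime field $F_0$, a real $0<\varepsilon\le1/2$, an integer $C\ge1$ and an integer
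$$d\ge c_0\,C\,\varepsilon^{-8}\log^3(C/\varepsilon).$$
There is a deterministic algorithm that, given any sufficiently large $n$, outputs in time $\mathrm{poly}(n)$ matrices $\Gamma_1,\dots,\Gamma_d\in F_0^{\,n\times Cn}$ such that, for every field $F\supseteq F_0$ and every subspace $W\subseteq F^{Cn}$,
$$\dim\sum_{j=1}^d\Gamma_jW\ \ge\ (1-\varepsilon)\min(d\dim W,\ n).$$

The dependence on $C$ is optimal up to logarithmic factors, because fewer than $C$ such maps have a common kernel. We have not optimized the dependence on $\varepsilon$.

### Method and credit

The key idea of Boucher, Geiselmann and Ulmer [BGU] is that codes closed under a Frobenius-twisted shift are modules over $L[X;\theta]/(X^d-1)$. Their dimension can therefore be read from degrees of skew polynomials.

In Section 2 we attach such a module to $\sum_j\Gamma_jW$. This reduces the problem to *graded* subspaces. The maps we use are the linearized-polynomial evaluation maps of [GRX], and Lemma 2 is a module-theoretic form of their reduction that remains valid over extension fields.

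The main new work is in Sections 3–5. There we condense graded subspaces using few maps, over a field whose size does not depend on $n$. We use the zig-zag product [RVW], its compatibility with monotone maps [DW1], leading coordinates [DS], and the folded Wronskian [GK].

Section 6 merges these maps along a curve, as in [DW2], and evaluates the curve at a point of high degree, as in [GK, GRX].

**Conventions.** We write $[n]=\{0,\dots,n-1\}$ and $\log=\log_2$. The symbol $\mathbb E$ denotes a uniform average. We use the following fact twice.

**Fact.** If $\Delta(x)$ is a square matrix over $F[x]$ with $\det\Delta\ne0$, then the corank of $\Delta(a)$ is at most the multiplicity of $a$ as a root of $\det\Delta$.

Indeed, if the corank is $s$, a constant invertible column operation makes $s$ columns divisible by $x-a$.

## 2. Skew quasi-cyclic codes

A subspace of $(F^N)^k$ is *graded* if it has the form $W_0\oplus\dots\oplus W_{k-1}$ with each $W_i\subseteq F^N$. For an arbitrary subspace $W\subseteq(F^N)^k$, put
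$$W_i=\{v_i: v\in W,\ v_{i'}=0\text{ for all }i'>i\},\qquad \operatorname{gr}W=\bigoplus_iW_i .$$
Then $\dim\operatorname{gr}W=\dim W$.

Let $L=\mathbb F_{p^d}$, with Frobenius automorphism $\theta$ and basis $\beta_1,\dots,\beta_d$ over $\mathbb F_p$. Let $1\le k\le d$, and let $\Phi=(\Phi_0|\cdots|\Phi_{k-1})$ with $\Phi_i\in L^{r\times N}$. Define $\mathbb F_p$-linear maps $\Gamma_j:(\mathbb F_p^N)^k\to L^r\cong\mathbb F_p^{dr}$ by
$$\Gamma_j(v)=\sum_{i\in[k]}\theta^i(\beta_j)\,\Phi_iv_i. \tag{1}$$

**Lemma 2.** Let $F$ be algebraically closed of characteristic $p$. For every subspace $W\subseteq(F^N)^k$,
$$\dim\sum_j\Gamma_jW\ \ge\ \frac{d-k+1}{d}\sum_{\sigma:L\hookrightarrow F}\dim\big(\sigma(\Phi)\operatorname{gr}W\big).$$

*Proof.* Let $\Lambda=L\otimes_{\mathbb F_p}F$, with $\theta$ acting as $\theta\otimes1$. Let
$$R=\Lambda[X;\theta]/(X^d-1),\qquad Xa=\theta(a)X.$$
Let $aX^i$ act on $\Lambda$ by $b\mapsto a\theta^i(b)$. By linear independence of automorphisms and a dimension count, $L[X;\theta]/(X^d-1)\cong\operatorname{End}_{\mathbb F_p}(L)$. Extending scalars gives $R\cong\operatorname{End}_F(\Lambda)$, and hence $R^r\cong\operatorname{Hom}_F(\Lambda,\Lambda^r)$.

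Put $U=\sum_j\Gamma_jW\subseteq\Lambda^r$ and $\mathcal C=\operatorname{Hom}_F(\Lambda,U)$. Then $\mathcal C$ is a right $R$-submodule of $R^r$, that is, a skew quasi-cyclic code. Its dimension over $F$ is $d\dim U$.

For $v\in W$, the element $f_v=\sum_i(\Phi_iv_i)X^i$ sends $\beta_j$ to $\Gamma_jv$. So $f_v\in\mathcal C$.

For $l\in[d]$, let $\mathcal T_l\subseteq\Lambda^r$ be the space of coefficients of $X^l$ in codewords of degree at most $l$. Filtering by degree gives $\dim_F\mathcal C=\sum_l\dim_F\mathcal T_l$.

Suppose that $v\in W$ vanishes beyond block $i$, that $a\in\Lambda$, and that $k-1\le l\le d-1$. The codeword $f_v\,aX^{l-i}$ has degree at most $l$, and its coefficient of $X^l$ is $\theta^i(a)\Phi_iv_i$. So for each of these $l$, the space $\mathcal T_l$ contains the $\Lambda$-module $\mathcal T$ generated by all the $\Phi_iW_i$. Therefore
$$d\dim U\ge(d-k+1)\dim_F\mathcal T.$$
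Finally, the isomorphism $\Lambda\cong\prod_\sigma F$ identifies $\mathcal T$ with $\bigoplus_\sigma\sigma(\Phi)\operatorname{gr}W$. ∎

## 3. Increasing maps that mix

A *circle map of period $\nu$* is a strictly increasing partial map $\pi$ from $\mathbb Z$ to $\mathbb Z$ whose domain is a union of residue classes modulo $\nu$, and which satisfies $\pi(x+\nu)=\pi(x)+\nu$. It induces a partial injection of $\mathbb Z/\nu$.

Give $\mathbb Z/\nu$ the uniform probability measure. Define an operator on $L^2(\mathbb Z/\nu)$ by $T_\pi f(x)=f(\pi(x))$ where $\pi$ is defined, and $T_\pi f(x)=0$ elsewhere. Then $\|T_\pi\|\le1$.

Adding a multiple of $\nu$ to $\pi$ does not change $T_\pi$. We always normalize $\pi$ so that the least point of its domain in $[\nu]$, if there is one, is mapped into $[\nu]$. Monotonicity and periodicity then give
$$\pi([\nu])\subseteq[2\nu]. \tag{2}$$

A list $(\pi_s)_{s\in[D]}$ of circle maps of period $\nu$ is *$\lambda$-mixing* if the operator $T=\mathbb E_sT_{\pi_s}$ satisfies
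$$\|Tf-\mathbb Ef\|\le\lambda\|f\|\quad\text{for all }f.$$

We need a standard derandomized construction of small-bias sets (compare [WX]).

**Lemma 3.** Given $q\ge2$ and $s\ge1$, one can find in time $\mathrm{poly}(q,s)$ elements $a_1,\dots,a_s\in\mathbb Z/q$ such that $|\mathbb E_i\chi(a_i)|\le3\sqrt{\ln(4q)/s}$ for every nontrivial character $\chi$.

*Proof.* Put $\eta=\sqrt{\ln(4q)/s}$ and
$$\Xi_j=\sum_{\chi\ne1}\ \sum_{\omega^4=1}\exp\Big(\eta\sum_{i\le j}\operatorname{Re}\big(\omega\chi(a_i)\big)\Big).$$
By Hoeffding's lemma, the average of $\Xi_{j+1}$ over all choices of $a_{j+1}$ is at most $\exp(\eta^2/2)\,\Xi_j$. Computing to inverse-polynomial relative precision, we can find a choice with $\Xi_{j+1}\le\exp(\eta^2)\,\Xi_j$.

Then $\Xi_s\le4q\exp(s\eta^2)=\exp(2s\eta^2)$. So the real and imaginary parts of each $\mathbb E_i\chi(a_i)$ have absolute value at most $2\eta$. ∎

The next lemma reduces the size of a mixing list to its square root. We unroll each circle $Q$ times before cutting it open. The cut then costs only an additive error $1/Q$, and these errors can be summed over arbitrarily many rounds.

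**Lemma 4.** Let $Q\ge1000$ be an integer. From a $\lambda$-mixing list of size $Q^{12}$ and period $\nu$, one can compute in time $\mathrm{poly}(Q,\nu)$ a $(\lambda+3/Q)$-mixing list of size $Q^6$ and period $Q^{13}\nu$.

*Proof.* Let the given list be $(\pi_s)_{s\in[D]}$, where $D=Q^{12}$, and let $T$ be its operator. For $s\in[D]$ and $x\in[(Q-1)\nu]$ in the domain of $\pi_s$, set
$$P(sQ\nu+x)=sQ\nu+\pi_s(x).$$
By (2) and periodicity, $\pi_s(x)\in[Q\nu]$. So $P$ is a strictly increasing partial map of $[DQ\nu]$ into itself. Extend it to a circle map of period $DQ\nu$.

Apply Lemma 3 with $q=DQ=Q^{13}$ to get elements $a_1,\dots,a_{Q^3}$. Since $9\ln(4Q^{13})\le Q$, their nontrivial character averages have absolute value at most $1/Q$. The new list consists of the $Q^6$ circle maps
$$x\mapsto P(x+a_i\nu)+a_j\nu .$$
Its operator is $VT_PV$, where $Vf(x)=\mathbb E_if(x+a_i\nu)$.

Let $\Pi$ be the orthogonal projection of $L^2(\mathbb Z/DQ\nu)$ onto the $\nu$-periodic functions. The operator $V$ is diagonal in the basis of characters. It fixes the $\nu$-periodic characters, and its other eigenvalues have absolute value at most $1/Q$. Hence $\|V-\Pi\|\le1/Q$, and
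$$\|VT_PV-\Pi T_P\Pi\|\le2/Q.$$

Identify the $\nu$-periodic functions isometrically with $L^2(\mathbb Z/\nu)$. For such a function $f$ and for $x\in[\nu]$,
$$\Pi T_Pf(x)=\frac1{DQ}\sum_{s\in[D]}\sum_{l\in[Q]}T_Pf(sQ\nu+l\nu+x)=\Big(1-\frac1Q\Big)Tf(x).$$
Thus $\Pi T_P\Pi=(1-1/Q)T\Pi$. This operator is within $\lambda+1/Q$ of $f\mapsto\mathbb Ef$, which proves the lemma. ∎

**Proposition 5.** Fix an integer $Q\ge1000$. Given a sufficiently large integer $\nu^*$, one can compute in time $\mathrm{poly}(\nu^*)$ a $(4/Q)$-mixing list of size $Q^6$ whose period $\nu$ satisfies
$$\nu^*-(\log\nu^*)^{O(1)}\le\nu\le\nu^*.$$

*Proof.* Put $Q_j=Q^{2^j}$, and let $g$ be least with $Q_g\ge9\ln(4\nu^*)$. For large $\nu^*$ we have $Q_g\le(9\ln(4\nu^*))^2$. Therefore
$$I:=\prod_{j<g}Q_j^{13}\le Q_g^{13}=(\log\nu^*)^{O(1)}.$$

Lemma 3 gives $Q_g^6$ translations that form a $(1/Q_g)$-mixing list of period $\lfloor\nu^*/I\rfloor$. Apply Lemma 4 with parameters $Q_{g-1},\dots,Q_0$ in turn. The sizes match because $Q_{j+1}^6=Q_j^{12}$.

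The final period is $I\lfloor\nu^*/I\rfloor$. The final error is at most $\sum_{j\le g}3/Q_j\le4/Q$. ∎

## 4. Load balancing

Let $1/\delta\ge10$ be an integer and let $0<\rho\le1$. Put
$$B=\Big\lceil\delta^{-2}\ln\frac1{\delta\rho}\Big\rceil .$$
Let $(\pi_s)_{s\in[D]}$ be a $\lambda$-mixing list of period $\nu$, with operator $T$ and with $\lambda\le\delta^2\rho/2$. Let $K$ be a multiple of $D^B$ such that $J=\rho K$ is an integer.

For $l\in[K]$, let $s_0(l),\dots,s_{B-1}(l)$ be the base-$D$ digits of $l\bmod D^B$. For $b\in[B]$, define a partial map $h_b:[K]\times[\nu]\to[\nu]$ by
$$h_b(l,u)=\pi_{s_b(l)}(u)\bmod\nu .$$
We call $l$ the *row* of the point $z=(l,u)$. The point $z$ is *good* if $h_b(z)$ is undefined for at most $\delta B$ values of $b$.

**Lemma 6.**

(a) In any $D^B$ consecutive rows, at least half of the points are good.

(b) Let $S$ be a set of at most $J\nu$ good points. There are subsets $S_b\subseteq S$ such that $h_b$ is defined and at most $J$-to-one on $S_b$, and $\mathbb E_b|S_b|\ge(1-5\delta)|S|$.

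*Proof.* (a) In these rows, the fraction of pairs $(z,b)$ with $h_b(z)$ undefined is $1-\langle1,T1\rangle\le\lambda$. By Markov's inequality, the fraction of points that are not good is at most $\lambda/\delta\le1/2$.

(b) Form $S_b$ by keeping $\min(J,|S\cap h_b^{-1}(y)|)$ points of $S$ from each fibre $h_b^{-1}(y)$. On average over $b$, at most $\delta|S|$ points are lost because $h_b$ is undefined. It remains to bound the number lost from overfull fibres.

Define
$$Y_b=\{y:|S\cap h_b^{-1}(y)|>J\},\qquad f=\mathbb E_b1_{Y_b},\qquad\mu=\mathbb Ef,\qquad\zeta=\frac{|S|}{K\nu}.$$
We have $\zeta\le\rho$ and $\|f\|^2\le\mu$. Since $J|Y_b|\le|S|$, we also have $\rho\mu\le\zeta$.

Choose $z=(l,u)$ uniformly from $[K]\times[\nu]$. Let $\xi_b$ be the indicator of the event that $h_b(z)$ is defined and lies in $Y_b$, and put $\xi=\mathbb E_b\xi_b$. The average number of points lost from overfull fibres, divided by $K\nu$, equals
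$$\mathbb E_z[1_S\,\xi]-\rho\mu. \tag{3}$$
Given $u$, the variables $\xi_b$ are independent and $\xi$ has mean $Tf(u)$. Since each $\pi_s$ is injective modulo $\nu$, we have $\mathbb E_z\xi\le\mu$.

Let $\mathcal E_1$ be the event $Tf(u)>\mu+\delta$. By mixing,
$$\Pr(\mathcal E_1)\le\lambda^2\mu/\delta^2\le\delta\rho\mu/2 .$$

Let $\mathcal E_2$ be the event $\xi>Tf(u)+2\delta$. Condition on $u$ and on $\xi_b=1$ for one index $b$. Then $\xi$ is still an average of $B$ independent variables in $[0,1]$, and its mean is at most $Tf(u)+1/B\le Tf(u)+\delta$. By Hoeffding's inequality, the conditional probability of $\mathcal E_2$ is at most $\exp(-2\delta^2B)\le\delta^2\rho^2$. Hence
$$2\delta\Pr(\mathcal E_2)\le\mathbb E_z[\xi\,1_{\mathcal E_2}]=\mathbb E_b\Pr(\xi_b=1\text{ and }\mathcal E_2)\le\delta^2\rho^2\mu .$$
So $\Pr(\mathcal E_2)\le\delta\rho\mu/2$.

Outside $\mathcal E_1\cup\mathcal E_2$ we have $\xi\le\mu+3\delta$, and $\xi\le1$ everywhere. Therefore (3) is at most
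$$\zeta(\mu+3\delta)+\delta\rho\mu-\rho\mu\le4\delta\zeta .$$
The total average loss is at most $5\delta|S|$. ∎

## 5. Condensing graded subspaces

In the next proposition, neither the number of maps nor the field depends on $r$. Moreover, both $M$ and $m$ are only polylogarithmic in the number $k$ of blocks.

**Proposition 7.** Fix integers $1/\delta\ge10$ and $c,k\ge1$, and put $\ell=\log(ck/\delta)$. There are positive integers
$$M=O(c\,\delta^{-4}\ell),\qquad m=O(\delta^{-2}\ell^2),$$
with absolute implied constants and with $M\le2^m$, for which the following holds.

Fix a prime $p$ and let $E=\mathbb F_{p^m}$. Given a sufficiently large integer $r^*$, one can compute in time $\mathrm{poly}(r^*)$ an integer $r$ with $(1-\delta)r^*\le r\le r^*$ and matrices $G_1,\dots,G_M\in E^{r\times kcr}$. For every field embedding $\tau:E\to F$ and every graded subspace $W\subseteq(F^{cr})^k$, they satisfy
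$$\mathbb E_j\dim\big(\tau(G_j)W\big)\ge(1-7\delta)\min(\dim W,r).$$

*Proof.* **Parameters.** Put $\rho=(1-\delta)/(2ck)$ and take $B$ as in Section 4. Set
$$Q=\lceil8/(\delta^2\rho)\rceil,\qquad D=Q^6,\qquad t=D^B/\delta,\qquad J=(1-\delta)t,$$
$$H=2ct,\qquad K=kH,\qquad A=4c/\delta^2,$$
$$M=AB,\qquad m=\lceil\log(2KA+1)\rceil .$$
These are integers, with $Q\ge1000$ and $J=\rho K$. Since $B=O(\delta^{-2}\ell)$, $\log D=O(\ell)$ and $B\le K$, the stated bounds on $M$ and $m$ hold.

Let $\gamma$ generate $E^\times$. Its order is at least $2KA$, hence at least $\max(2K,At)$.

Apply Proposition 5 with $\nu^*=\lfloor r^*/t\rfloor$, and put $r=t\nu$. For large $r^*$ we have $(1-\delta)r^*\le r\le r^*$. Since $4/Q\le\delta^2\rho/2$, Lemma 6 applies to the resulting list.

**Construction.** For $i\in[k]$, the rows $iH\le l<(i+1)H$ contain at least $H\nu/2=cr$ good points, by Lemma 6(a). Use the first $cr$ of them to index the coordinates of block $i$ of $(E^{cr})^k$. Points are ordered lexicographically, with the row compared first.

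Whenever $h_b$ is defined at $z=(l,u)$, put
$$\phi_b(z)=2l\nu+\pi_{s_b(l)}(u).$$
By (2), $\phi_b$ is strictly increasing on its domain, and
$$\phi_b(z)=\kappa_b(z)\,\nu+h_b(z)\quad\text{with }\kappa_b(z)\in\{2l,2l+1\}.$$

For a vector $v=(v_z)$, define polynomials
$$\Psi_{b,y}(v;x)=\sum_{z:\ h_b(z)=y}v_z\,x^{\kappa_b(z)}\qquad(y\in[\nu]).$$
The $M$ maps are indexed by pairs $(a,b)\in[A]\times[B]$:
$$G_{a,b}\,v=\big(\Psi_{b,y}(v;\gamma^{at+j})\big)_{y\in[\nu],\ j\in[t]}\in E^{r}.$$

**Choice of a basis.** Identify $E$ with $\tau(E)$. Passing to a graded subspace of $W$, we may assume that its dimension is
$$w=\min(\dim W,J\nu)\ge(1-\delta)\min(\dim W,r).$$

Gaussian elimination in each block gives a basis $(v^z)_{z\in S}$, indexed by a set $S$ of $w$ good points. Each $v^z$ is supported in a single block, and its last nonzero coordinate is a $1$ in position $z$.

Take the sets $S_b$ from Lemma 6(b), and fix $b$. Put $n_y=|S_b\cap h_b^{-1}(y)|$, so that $n_y\le J$. Let $\Delta(x)$ be the square matrix with columns indexed by $z\in S_b$, rows indexed by pairs $(y,j)$ with $j\in[n_y]$, and entries
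$$\Delta_{(y,j),z}(x)=\Psi_{b,y}(v^z;\gamma^jx).$$

**The determinant is nonzero.** Substitute $x=\omega^\nu$, where $\omega$ is a new variable, and multiply row $(y,j)$ by $\omega^y$. The entry in row $(y,j)$ and column $z$ becomes
$$\sum_{z':\ h_b(z')=y}v^z_{z'}\,\gamma^{j\kappa_b(z')}\,\omega^{\phi_b(z')}.$$
Only points $z'\le z$ contribute, and $\phi_b$ is strictly increasing. So column $z$ has degree at most $\phi_b(z)$. Its coefficient of $\omega^{\phi_b(z)}$ is $\gamma^{j\kappa_b(z)}$ in the rows with $y=h_b(z)$, and zero in all other rows.

The matrix of these coefficients is block diagonal after reordering the columns. The block for $y$ is a Vandermonde matrix with nodes $\gamma^{\kappa_b(z)}$, for $z\in S_b\cap h_b^{-1}(y)$. Within one fibre the exponents $\kappa_b(z)$ are distinct, because $\phi_b$ is injective. They lie in $[2K]$, so the nodes are distinct. Hence $\det\Delta\ne0$.

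**Counting roots.** If $z$ is in block $i$, all entries of column $z$ of $\Delta(x)$ have the form $x^{2iH}$ times a polynomial of degree less than $2H$. So $\det\Delta$ has at most $2H|S_b|=4ct|S_b|$ nonzero roots, counted with multiplicity.

Let $\eta_a$ be the dimension of the kernel of $G_{a,b}$ on $\operatorname{span}(v^z:z\in S_b)$. For each $j'\in[t-J]$, every row of $\Delta(\gamma^{at+j'})$ records one output coordinate of $G_{a,b}$. So this matrix has corank at least $\eta_a$.

The points $\gamma^{at+j'}$ are distinct and nonzero, and $t-J=\delta t$. The Fact therefore gives
$$\delta t\sum_{a\in[A]}\eta_a\le4ct|S_b|,$$
which says that $\mathbb E_a\eta_a\le\delta|S_b|$. Averaging over $b$, we obtain
$$\mathbb E_{a,b}\dim G_{a,b}W\ge(1-\delta)\,\mathbb E_b|S_b|\ge(1-\delta)(1-5\delta)\,w.$$
The lower bound on $w$ completes the proof. ∎

## 6. Proof of Theorem 1

### Characteristic $p$

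Dimensions are unchanged by extension of scalars, so we may assume that $F$ is algebraically closed.

**Parameters.** Put
$$\delta=1/\lceil12/\varepsilon\rceil,\qquad k=\lfloor\delta d\rfloor,\qquad c=4C/\delta .$$
For large $c_0$ we have $k\ge\delta d/2\ge1$. Take $M$ and $m$ from Proposition 7. Then
$$mM/\delta=O\big(C\varepsilon^{-8}\log^3(Cd/\varepsilon)\big).$$
If $c_0$ is a large enough absolute constant, the hypothesis on $d$ therefore gives $d\ge mM/\delta$.

Put $e=\lfloor d/m\rfloor$ and $d'=me$. Then
$$e\ge M/\delta,\qquad d'\ge(1-\delta)d,\qquad d'-k\ge(1-2\delta)d .$$
Apply Proposition 7 with $r^*=\lfloor n/d'\rfloor$. For large $n$,
$$(1-2\delta)n\le d'r\le n,\qquad kcr\ge2Cdr\ge Cn. \tag{4}$$

**Construction.** Choose distinct $y_1,\dots,y_M\in E$, which is possible since $M\le2^m$. Let $G(y)$ be the matrix over $E[y]$ of degree less than $M$ with $G(y_j)=G_j$ for all $j$.

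Let $L=E(\alpha)$ be the extension of $E$ of degree $e$, so that $[L:\mathbb F_p]=d'$. Put $\Phi=G(\alpha)$. Formula (1), with $d'$ in place of $d$ and with $N=cr$, defines maps
$$\Gamma_1,\dots,\Gamma_{d'}:\mathbb F_p^{kcr}\to\mathbb F_p^{d'r}.$$
By (4), we may restrict them to the first $Cn$ coordinates and pad their outputs with zeros to length $n$. We then add $d-d'$ zero maps.

The fields $E,L$ and the elements $\gamma,\alpha,y_j,\beta_j$ do not depend on $n$. So the construction takes time $\mathrm{poly}(n)$.

**Expansion.** Let $W\subseteq F^{Cn}\subseteq(F^{cr})^k$ have dimension $w$. Fix an embedding $\tau:E\to F$. By Proposition 7, some $\tau(G_j)$ has rank
$$s\ge(1-7\delta)\min(w,r)$$
on $\operatorname{gr}W$. Hence the matrix of $\tau(G)(y)$ on a basis of $\operatorname{gr}W$ has an $s\times s$ submatrix with nonzero determinant. This determinant has degree at most $Ms$.

The $e$ embeddings $\sigma:L\to F$ that extend $\tau$ send $\alpha$ to distinct points, and $\sigma(\Phi)=\tau(G)(\sigma(\alpha))$. By the Fact, the coranks of the submatrix at these points sum to at most $Ms$. So
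$$\sum_{\sigma|_E=\tau}\dim\big(\sigma(\Phi)\operatorname{gr}W\big)\ge(e-M)s\ge(1-8\delta)\,e\min(w,r).$$

Sum over the $m$ embeddings $\tau$ and apply Lemma 2:
$$\begin{aligned}
\dim\sum_j\Gamma_jW&\ge(1-8\delta)(d'-k)\min(w,r)\\
&\ge(1-8\delta)(1-2\delta)\min(dw,dr)\\
&\ge(1-12\delta)\min(dw,n).
\end{aligned}$$
The last step uses (4). Since $12\delta\le\varepsilon$, this proves the theorem in characteristic $p$.

### Characteristic zero

Take the matrices constructed for $p=2$ and read their entries as the integers $0$ and $1$.

Let $F\supseteq\mathbb Q$. By Chevalley's extension theorem, the $2$-adic valuation extends to a valuation of $F$. Its valuation ring $\mathcal O$ has a residue field of characteristic $2$.

Let the columns of a matrix $Y$ form a basis of $W$, and put $w=\dim W$. Multiply $Y$ on the right by the inverse of a $w\times w$ submatrix whose determinant has least valuation. By Cramer's rule, $Y$ now has entries in $\mathcal O$. It also contains an identity submatrix, so its reduction modulo the maximal ideal has rank $w$.

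The rank of $(\Gamma_1Y|\cdots|\Gamma_dY)$ is at least the rank of its reduction. By the case of characteristic $2$, the latter is at least $(1-\varepsilon)\min(dw,n)$. ∎

## 7. A by-product: elementary monotone expanders

The construction of [B, BY] has been the only known proof that constant-degree monotone expanders exist (see [D]). Proposition 5 gives an elementary one.

Take a $\lambda$-mixing list of constant size with $\lambda\le10^{-4}$, and write $\mu$ for the uniform measure on $[\nu]$. The set $Z_0=\{x:T1(x)<0.95\}$ has measure at most $400\lambda^2$. Starting from $Z=Z_0$, repeatedly add to $Z$ a point $x\notin Z$ with $T1_Z(x)>0.05$.

If $Z_0$ is empty, nothing is added. Otherwise $|Z|$ cannot reach $2|Z_0|$, because at that moment we would have
$$0.025\,\mu(Z)\le\langle1_Z,T1_Z\rangle\le(\mu(Z)+\lambda)\,\mu(Z),$$
which is false. So the final complement $Y=[\nu]\setminus Z$ has measure at least $1-800\lambda^2$, and $T1_Y\ge0.9$ on $Y$.

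Let $S\subseteq Y$ with $0<|S|\le|Y|/2$, and let $S'$ be the set of its images in $Y$ under the maps $\pi_s\bmod\nu$. Then
$$0.9\,\mu(S)\le\langle1_S,T1_{S'}\rangle\le\mu(S)\mu(S')+\lambda\sqrt{\mu(S)\mu(S')}.$$
This forces $|S'|>1.5|S|$. By (2), each $\pi_s\bmod\nu$ splits into two increasing partial maps of $[\nu]$. Their restrictions to $Y$ form a monotone expander of constant degree.

## References

[B] J. Bourgain, Expanders and dimensional expansion, *C. R. Math.* 347 (2009).

[BGU] D. Boucher, W. Geiselmann, F. Ulmer, Skew-cyclic codes, *Appl. Algebra Engrg. Comm. Comput.* 18 (2007); arXiv, 2006.

[BY] J. Bourgain, A. Yehudayoff, Expansion in $\mathrm{SL}_2(\mathbb R)$ and monotone expanders, *Geom. Funct. Anal.* 23 (2013).

[CDG] G. Cohen, D. Doron, N. Goldgraber, Algebraic-geometric Parvaresh–Vardy subspace designs and rank condensers, arXiv:2609.32834.

[D] Z. Dvir, Tensor rank and dimension expanders, arXiv:2511.02670.

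[DS] Z. Dvir, A. Shpilka, Towards dimension expanders over finite fields, *Combinatorica* 31 (2011).

[DW1] Z. Dvir, A. Wigderson, Monotone expanders: constructions and applications, *Theory Comput.* 6 (2010).

[DW2] Z. Dvir, A. Wigderson, Kakeya sets, new mergers, and old extractors, *SIAM J. Comput.* 40 (2011).

[FG] M. Forbes, V. Guruswami, Dimension expanders via rank condensers, arXiv:1411.7455.

[GGH] R. Goyal, V. Guruswami, J.-T. Hsieh, Explicit constant-alphabet subspace design codes, arXiv:2604.15218.

[GK] V. Guruswami, S. Kopparty, Explicit subspace designs, *Combinatorica* 36 (2016).

[GRSZ] Z. Guo, R. Raj, C. Shangguan, Z. Zhang, Explicit rank extractors and subspace designs via function fields, with applications to strong blocking sets, arXiv:2604.13431.

[GRX] V. Guruswami, N. Resch, C. Xing, Lossless dimension expanders via linearized polynomials and subspace designs, CCC 2018; *Combinatorica* 41 (2021).

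[GXY] V. Guruswami, C. Xing, C. Yuan, Subspace designs based on algebraic function fields, arXiv:1704.05992.

[JR] U. Jezernik, M. Reineke, Optimality of finite field dimension expanders, arXiv:2610.32394.

[LZ] A. Lubotzky, E. Zelmanov, Dimension expanders, *J. Algebra* 319 (2008).

[RVW] O. Reingold, S. Vadhan, A. Wigderson, Entropy waves, the zig-zag graph product, and new constant-degree expanders, *Ann. of Math.* 155 (2002).

[WX] A. Wigderson, D. Xiao, Derandomizing the Ahlswede–Winter matrix-valued Chernoff bound using pessimistic estimators, and applications, *Theory Comput.* 4 (2008).
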